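# Rate of convergence to equilibrium of asymmetric exclusion processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every translation-invariant, irreducible exclusion process on $\mathbb Z^d$, with or without drift, the equilibrium variance of $S(t)f$ is $O(t^{-d/2})$ for each cylinder function $f$. We also obtain bounds in every $L^q$ and for almost every initial configuration. For finite-range jumps in $d\ge3$ we find the exact asymptotics of $S(t)f$ and deduce a local limit theorem for the second class particle. The exponent $d/2$ is also optimal in $d=2$. For the partially asymmetric nearest-neighbor process in $d=1$ the exponent is $2/3$. The main tool is a Nash inequality for increasing functions in which the density is treated as a variable.

*Key words:* asymmetric exclusion, decay to equilibrium, second class particle, Nash inequality. *Subject classification:* 60K35, 82C22.

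## 1. Introduction

A particle system with a conservation law forgets its initial state slowly, because an excess of particles can only be spread out. In infinite volume one therefore expects polynomial convergence to equilibrium. For reversible dynamics this has been proved in considerable generality, either by duality or by combining a spectral gap estimate with a control of how the semigroup spreads. When the jumps have a drift, neither argument applies as it stands. In this article we bound the rate of convergence of the exclusion process with an arbitrary translation-invariant jump law.

The process goes back to Spitzer (1970). Fix a probability $p$ on $\mathbb Z^d$ and place at most one particle on each site. Each particle waits an exponential time of mean one, chooses a displacement according to $p$, and moves if the target is empty. The Bernoulli product measure $\nu_\rho$ of density $\rho$ is invariant. For $0<\rho<1$ it is reversible only when $p$ is symmetric.

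Let $S(t)$ be the semigroup and $f$ a cylinder function. We study
$$
S(t)f(\eta)-\nu_\rho f . \tag{1.1}
$$
As Ferrari, Galves and Landim (2000) point out, no decay uniform in $\eta$ is possible. The basic question is thus the size of (1.1) when $\eta$ is sampled from $\nu_\rho$.

If $p$ is symmetric with finite range and $f=\eta(0)$, then $S(t)f$ is a weighted average of the initial configuration over a region of diameter $\sqrt t$, and its variance is of order $t^{-d/2}$. With a drift, $S(t)f$ is a nonlinear function of the configuration. Van Beijeren, Kutner and Spohn (1985) predicted that density fluctuations then spread diffusively in $d\ge3$ and faster in lower dimensions. Their prediction suggests a variance of order
$$
t^{-2/3}\quad(d=1),\qquad t^{-1}(\log t)^{-1/3}\quad(d=2),\qquad t^{-d/2}\quad(d\ge3).
$$

The natural first attempt is Nash's method. Besides the Dirichlet form, it needs a norm of $S(t)f$ which stays bounded in time. Coupling provides one, namely the sum over $x$ of the mean effect on $S(t)f$ of flipping $\eta(x)$. But this is an $L^1$ quantity, and used directly it does not control the variance at the right order.

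Our observation is that, for an increasing function, this sum is the derivative of the expectation with respect to $\rho$. The function $S(t)f$ does not depend on $\rho$, and every $\nu_\rho$ is invariant. So we can let the density vary with time. We prove a Nash inequality whose error term is a derivative in the density (Theorem 2.2). Applied to $(S(t)f-k)_+$, it becomes a first order differential inequality in $(t,\rho)$, which we integrate along its characteristics. This gives the bound $t^{-d/2}$ for every $p$ (Theorem 2.1). We then determine the true exponent (Theorem 2.3) and, for $d\ge3$, the leading term of (1.1) (Theorem 2.4).

Polynomial decay for reversible conservative systems was obtained by Bertini and Zegarlinski (1999), Janvresse, Landim, Quastel and Yau (1999), Cancrini, Cesi and Roberto (2005), and Gu and Yang (2025), among others. The second and the last of these give exact asymptotics, for symmetric zero-range and for reversible non-gradient exclusion processes respectively. Ferrari, Galves and Landim (2000) used duality to treat symmetric exclusion from a large class of initial measures.

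For asymmetric exclusion, the known results mostly concern time integrals or spatial averages of the two-point function. See Landim and Yau (1997), Chang, Landim and Olla (2001), Sethuraman (2000), Bernardin (2004), Landim, Quastel, Salmhofer and Yau (2004), and Yau (2004). Much more is known about the two-point function for nearest-neighbor jumps in $d=1$; see Ferrari and Spohn (2006), Balázs and Seppäläinen (2010), and Landon and Sosoe (2023). We know of no earlier polynomial upper bound on the variance of (1.1) in the presence of a drift.

Several ingredients are borrowed. Conditioning on the numbers of particles in blocks comes from the works on reversible systems above, and the truncation is De Giorgi's. Differentiating in the density is the Margulis–Russo method for sharp thresholds (Russo (1982)). Integrating a two-parameter differential inequality along a line is familiar in percolation (Aizenman and Grimmett (1991)). The approximation by finitely many variables in the proof of Theorem 2.4 is in the spirit of Friedgut (1998). Lemma 3.3 uses a multiscale argument as in Gonçalves and Jara (2014).

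## 2. Notation and results

Let $p$ be a probability on $\mathbb Z^d\setminus\{0\}$ whose support generates the group $\mathbb Z^d$. The exclusion process $\eta_t$ on $\{0,1\}^{\mathbb Z^d}$ has generator
$$
Lf(\eta)=\sum_{x,y}p(y-x)\,\eta(x)(1-\eta(y))\,[f(\eta^{x,y})-f(\eta)],
$$
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. Let $\nabla_xf(\eta)$ be the value of $f$ with $\eta(x)$ set to $1$ minus its value with $\eta(x)$ set to $0$. Denote by $\mathcal C$ the set of continuous functions with
$$
|\!|\!|f|\!|\!|:=\sum_x\|\nabla_xf\|_\infty<\infty .
$$

We use the following standard facts (Liggett (1985), Chapters I and VIII). The set $\mathcal C$ lies in the domain of $L$ and is preserved by $S(t)$. If $f$ is increasing, so is $S(t)f$. Every $\nu_\rho$ is invariant. The adjoint $S^*(t)$ in $L^2(\nu_\rho)$ is the exclusion semigroup with jump law $z\mapsto p(-z)$, which also governs the holes $1-\eta_t$.

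Write $\tilde f(\rho)=\nu_\rho f$ and $\chi=\rho(1-\rho)$. Let $\|\cdot\|_q$ be the norm of $L^q(\nu_\rho)$, and let $\mathbb P$, $\mathbb E$ and $\operatorname{Cov}$ refer to the process started from $\nu_\rho$.

**Theorem 2.1.** *There is a constant $C$, depending only on $p$, such that the following hold for all $\rho\in[0,1]$ and all cylinder functions $f,f'$.*

*(a) Convergence in $L^q$: for all $q\ge1$ and $t\ge0$,*
$$
\|S(t)f-\nu_\rho f\|_q\le C\,q^{1+d/4}\,|\!|\!|f|\!|\!|\,(1+t)^{-d/4}.
$$

*(b) Decay of correlations: for all $t\ge0$,*
$$
|\operatorname{Cov}(f'(\eta_0),f(\eta_t))|\le C\,|\!|\!|f'|\!|\!|\;|\!|\!|f|\!|\!|\,(1+t)^{-d/2}.
$$

*(c) Almost sure convergence: for $\nu_\rho$-almost every $\eta$ and all large $t$,*
$$
|S(t)f(\eta)-\nu_\rho f|\le C\,|\!|\!|f|\!|\!|\,(\log t)^{1+d/4}\,t^{-d/4}.
$$

**Remarks.** No moment of $p$ is required. Translation invariance plays no essential role either. The proof applies unchanged to a doubly stochastic kernel $p(x,y)$ such that $p(x,y)+p(y,x)$ is bounded below on nearest neighbors. On the other hand, the initial configuration is always typical for $\nu_\rho$. We do not treat the general mixing initial measures that Ferrari, Galves and Landim (2000) allow in the symmetric case.

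The proof of Theorem 2.1 rests on a static inequality. For $w\in\mathcal C$ and $0<\rho<1$, recall the Margulis–Russo formulas
$$
\operatorname{Cov}(\eta(x),w)=\chi\,\nu_\rho(\nabla_xw),\qquad \frac{d}{d\rho}\,\nu_\rho w=\sum_x\nu_\rho(\nabla_xw), \tag{2.1}
$$
and put
$$
\mathcal E(w)=\sum_{|x-y|=1}\int\big(w(\eta^{x,y})-w(\eta)\big)^2\,d\nu_\rho .
$$

**Theorem 2.2.** *There is a constant $C=C(d)$ such that, for every nonnegative increasing $w\in\mathcal C$, every $\rho\in(0,1)$ and every integer $\ell\ge1$,*
$$
\nu_\rho\{w=0\}\;\nu_\rho(w^2)\le C\ell^2\,\mathcal E(w)+6\,\ell^{-d/2}\,\frac{d}{d\rho}\,\nu_\rho(w^2).
$$

For the remaining results, $p$ has finite range and $0<\rho<1$. Put
$$
m=\sum_z z\,p(z),\qquad v=v(\rho)=(1-2\rho)\,m .
$$
Run two copies of the process with the same clocks. Their initial configurations differ at the origin, agree elsewhere, and have law $\nu_\rho$ off the origin. At time $t$ they differ at a single site $X_t$, the position of the *second class particle*. Let $\pi_t$ be the law of $X_t$. By (2.1) and this coupling,
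$$
\chi\,\pi_t(y)=\operatorname{Cov}(\eta_0(0),\eta_t(y)),\qquad
|\nu_\rho(\nabla_xS(t)f)|\le\sum_z\|\nabla_zf\|_\infty\,\pi_t(z-x). \tag{2.2}
$$
In particular, Theorem 2.1 (b) gives $\sup_y\pi_t(y)\le C\chi^{-1}(1+t)^{-d/2}$.

**Theorem 2.3.** *Let $f$ be a cylinder function with $\tilde f'(\rho)\ne0$, and let $V(t)=\|S(t)f-\nu_\rho f\|_2^2$. The following bounds hold for large $t$, with positive constants depending on $p$, $\rho$ and $f$.*

*(a) If $d\ge3$, or if $m=0$, then $c\,t^{-d/2}\le V(t)\le C\,t^{-d/2}$.*

*(b) If $d=2$, then $c\,t^{-1}(\log t)^{-2}\le V(t)\le C\,t^{-1}$.*

*(c) If $d=1$, $p(1)+p(-1)=1$ and $p(1)\notin\{0,\frac12,1\}$, then for every $\varepsilon>0$,*
$$
c\,t^{-2/3}\le V(t)\le C_\varepsilon\,t^{-2/3+\varepsilon}.
$$

Part (c) uses two known estimates for that process:
$$
\mathbb E|X_t-vt|\le Ct^{2/3},\qquad \mathbb P\big(|X_t-vt|>t^{2/3+\varepsilon}\big)\le C_\varepsilon\,t^{-1}\qquad(t\ge1). \tag{2.3}
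$$
The first is due to Balázs and Seppäläinen (2010). The second, which holds uniformly for $\rho$ in compact subsets of $(0,1)$, is a weak form of the tail estimate of Landon and Sosoe (2023).

To describe the leading term in $d\ge3$ we use the equilibrium fluctuation theorem of Chang, Landim and Olla (2001); see also Chapter 7 of Komorowski, Landim and Olla (2012). Let $\tau_y$ denote translation, so that $\tau_y\eta(0)=\eta(y)$. Given $t$, put $N=\lfloor\sqrt t\rfloor$ and
$$
Y(G)=N^{-d/2}\sum_xG(x/N)\,(\eta(x)-\rho).
$$
The theorem provides a symmetric positive definite matrix $D=D(\rho)$, with heat kernel
$$
g_t(x)=(4\pi t)^{-d/2}(\det D)^{-1/2}\exp\{-x\cdot D^{-1}x/4t\}.
$$
We need only the following consequence of it.

**(F)** *Let $d\ge3$, $G,H\in C_c^\infty(\mathbb R^d)$ and $y=\lfloor vt\rfloor$. As $t\to\infty$, the pair $\big(Y(G)(\eta_0),\,\tau_yY(H)(\eta_t)\big)$ converges in law to a centered Gaussian vector with variances $\chi\int G^2$ and $\chi\int H^2$, and covariance $\chi\int G\,(g_1*H)$.*

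**Theorem 2.4.** *Let $d\ge3$ and let $f$ be a cylinder function. As $t\to\infty$:*

*(a) for every $q<\infty$,*
$$
t^{d/4}\,\Big\|S(t)f-\nu_\rho f-\tilde f'(\rho)\sum_xg_t(x+vt)\,(\eta(x)-\rho)\Big\|_q\to0;
$$

*(b)*
$$
\|S(t)f-\nu_\rho f\|_2^2=\frac{\chi\,\tilde f'(\rho)^2}{(8\pi t)^{d/2}\sqrt{\det D}}+o(t^{-d/2});
$$

*(c)*
$$
t^{d/2}\sup_y\big|\mathbb P(X_t=y)-g_t(y-vt)\big|\to0 .
$$

**Remarks.** Part (b) is the counterpart, for a process with drift, of the formulas of Janvresse, Landim, Quastel and Yau (1999) and of Gu and Yang (2025). Statement (F) concerns averages over $t^{d/2}$ sites, while (a) and (c) hold at a single site. Two questions remain open when $m\neq0$: the power of the logarithm in $d=2$, and the exponent $2/3$ for general jump laws in $d=1$.

## 3. Proofs

We write $\|\cdot\|=\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\nu_\rho)$. For a finite set $A$, let $\Psi_A=\prod_{x\in A}(\eta(x)-\rho)$. These functions are orthogonal. In the proofs of Theorems 2.1 and 2.2, constants depend only on $p$. Afterwards they may also depend on $\rho$ and $f$.

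We begin with three estimates that are used repeatedly. Tile $\mathbb Z^d$ by the *blocks* $\ell x+\{0,\dots,\ell-1\}^d$. Let $\Pi_\ell w$ be the average of $w$ over independent uniform permutations of the sites of each block. Then $\Pi_\ell$ is an orthogonal projection in every $L^2(\nu_\rho)$. It preserves $\mathcal C$ and the class of increasing functions. Also $\Pi_1$ is the identity and $\Pi_{2\ell}\Pi_\ell=\Pi_{2\ell}$.

**Lemma 3.1.** *Let $w\in\mathcal C$ and $0<\rho<1$.*

*(a) $\|w-\Pi_\ell w\|^2\le C\ell^2\,\mathcal E(w)$, with $C=C(d)$.*

*(b) If $w$ is increasing and $\Lambda$ is a union of blocks, possibly empty, then*
$$
\big\|\Pi_\ell w-\nu_\rho(\Pi_\ell w\mid\eta_\Lambda)\big\|_1\le6\,\ell^{-d/2}\sum_{x\notin\Lambda}\nu_\rho(\nabla_xw).
$$

*(c) If $|A|\ge2$ and $(a_x)$ is finitely supported, then*
$$
\Big\|\Pi_\ell\sum_xa_x\Psi_{A+x}\Big\|^2\le C_A\,\ell^{-d}\sum_xa_x^2 .
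$$

*Proof.* (a) The operator $\Pi_\ell$ is the product of the commuting projections $\Pi_B$ which average over the permutations of one block $B$. Hence $\|w-\Pi_\ell w\|^2\le\sum_B\|w-\Pi_Bw\|^2$. The nearest-neighbor symmetric exclusion process in a cube of side $\ell$ has spectral gap at least $c\ell^{-2}$, whatever the number of particles (Quastel (1992)). Applying this in each block gives (a).

(b) Let $n=\ell^d$ and let $K$ be the number of particles in a block $B$. We first show that, for increasing $\varphi$,
$$
E|\varphi(K)-E\varphi(K)|\le6\,n^{-1/2}\,\chi^{-1}\operatorname{Cov}(K,\varphi(K)). \tag{3.1}
$$
Such a $\varphi$ is a constant plus a nonnegative combination of the indicators $\mathbf 1\{K>j\}$, $0\le j<n$. It suffices to treat one indicator. With $P=\nu_\rho\{K>j\}$, the left side of (3.1) is $2P(1-P)$, and
$$
\operatorname{Cov}(K,\mathbf 1\{K>j\})=P(1-P)\big(E[K\mid K>j]-E[K\mid K\le j]\big).
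$$

Put $Z=K-n\rho$. If $j\ge n\rho$, then $E[Z\mid K>j]\ge E[Z\mid Z>0]\ge\frac12E|Z|$, while $E[Z\mid K\le j]\le0$. The case $j<n\rho$ is symmetric. So the difference of the conditional means is at least $\frac12E|Z|$. Since $EZ^2=n\chi$ and $EZ^4\le n\chi(3n\chi+1)\le2n^2\chi$, Hölder's inequality gives
$$
E|Z|\ge(EZ^2)^{3/2}(EZ^4)^{-1/2}\ge\chi\sqrt{n/2}.
$$
This proves (3.1).

Let $E_B$ integrate out the variables in $B$. For a fixed configuration outside $B$, the function $\Pi_\ell w$ is an increasing function of $K$. Moreover $\operatorname{Cov}(K,\Pi_\ell w)=\operatorname{Cov}(K,w)$. By (3.1) and (2.1),
$$
\|\Pi_\ell w-E_B\Pi_\ell w\|_1\le6\,n^{-1/2}\sum_{x\in B}\nu_\rho(\nabla_xw).
$$
The operators $E_B$ are commuting contractions of $L^1$. Integrating out the blocks outside $\Lambda$ one at a time and adding the errors gives (b).

(c) The function $\Pi_\ell\Psi_{A+x}$ is the average of $\Psi_{A'}$ over the orbit of $A+x$ under block permutations. This orbit has at least $c_An^{|A|}\ge c_An^2$ elements, so $\|\Pi_\ell\Psi_{A+x}\|^2\le C_An^{-2}$. Different orbits give orthogonal functions. All the sets in one orbit meet a common block, so an orbit contains at most $|A|n$ translates of $A$. The Schwarz inequality within each orbit gives (c). ∎

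**Proof of Theorem 2.2.** Put $M=\Pi_\ell(w^2)$ and $P=\Pi_\ell\mathbf 1\{w=0\}$. By the Schwarz inequality for the average over permutations, $(\Pi_\ell w)^2\le(1-P)M$. Thus $PM\le M-(\Pi_\ell w)^2$, and
$$
\nu_\rho(PM)\le\|w-\Pi_\ell w\|^2 .
$$
Since $0\le P\le1$,
$$
\nu_\rho\{w=0\}\,\nu_\rho(w^2)=\nu_\rho(P)\,\nu_\rho(M)\le\nu_\rho(PM)+\|M-\nu_\rho M\|_1 .
$$
Bound the first term by Lemma 3.1 (a). For the second, apply Lemma 3.1 (b) to the increasing function $w^2$ with $\Lambda=\emptyset$, and use (2.1). ∎

We turn to the dynamics. Let $f$ be a cylinder function, $k\in\mathbb R$, $u_t=S(t)f$ and $w_t=(u_t-k)_+$. For real $a,b$,
$$
2a_+(b-a)\le b_+^2-a_+^2-(b_+-a_+)^2 .
$$
Since $\nu_\rho(L(w_t^2))=0$ and $\nu_\rho$ is invariant under exchanges, it follows that
$$
\frac{d}{dt}\,\nu_\rho(w_t^2)=2\nu_\rho(w_tLu_t)
\le-\frac12\sum_{x,y}p(y-x)\int\big(w_t(\eta^{x,y})-w_t(\eta)\big)^2d\nu_\rho
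\le-c\,\mathcal E(w_t). \tag{3.2}
$$
The last step holds because the support of $p$ generates $\mathbb Z^d$. Each nearest-neighbor exchange is therefore a product of a bounded number of exchanges along jumps of $p$. Taking $k<\min f$ in (3.2) gives
$$
\int_s^\infty\mathcal E(u_t)\,dt\le C\,\|u_s-\nu_\rho f\|^2 . \tag{3.3}
$$
The same bounds hold for $S^*(t)$.

**Lemma 3.2.** *Let $f$ be an increasing cylinder function with $|\!|\!|f|\!|\!|\le1$, and put $\sigma(t)=\sup_\rho\|u_t-\tilde f(\rho)\|_{L^2(\nu_\rho)}$. There is $C_1=C_1(p)$ with the following property. Let $\ell\ge1$ be an integer, $r>0$, $0<\varepsilon\le1$, and let $\sigma>0$ satisfy $\sigma\ge\sigma(t)$. Then, for all $t'\ge t+C_1r\ell^2$ and $0<\rho<1$,*
$$
\nu_\rho\Big[\big(|u_{t'}-\tilde f(\rho)|-6r\ell^{-d/2}-\varepsilon\sigma\big)_+^2\Big]\le2\sigma^2e^{-\varepsilon^2r/2}.
$$

*Proof.* By (2.1), $\tilde f$ is increasing and $1$-Lipschitz. The function $\sigma(\cdot)$ is nonincreasing. Put
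$$
\delta=6r\ell^{-d/2},\qquad k=\tilde f(\rho)+\delta+\varepsilon\sigma,\qquad F(s,\alpha)=\nu_\alpha\big[(u_s-k)_+^2\big].
$$
We claim that $F(t',\rho)\le\sigma^2e^{-\varepsilon^2r/2}$. If $\rho+\delta\ge1$, then $u_{t'}\le\max f=\tilde f(1)\le k$ and the claim is trivial. So assume $\rho+\delta<1$.

Let $s\ge t$ and $\alpha\in[\rho,\rho+\delta]$. Under $\nu_\alpha$, the function $u_s$ has mean $\tilde f(\alpha)\le k-\varepsilon\sigma$ and variance at most $\sigma^2$. Hence $F(s,\alpha)\le\sigma^2$. By Cantelli's inequality,
$$
\nu_\alpha\{u_s\le k\}\ge\frac{\varepsilon^2}{1+\varepsilon^2}\ge\frac{\varepsilon^2}2 .
$$
Apply Theorem 2.2 at density $\alpha$ to the increasing function $(u_s-k)_+$, and use (3.2). We obtain
$$
\frac{\varepsilon^2}2\,F\le-C_1\ell^2\,\partial_sF+6\,\ell^{-d/2}\,\partial_\alpha F . \tag{3.4}
$$

The function $F$ is differentiable, because $\partial_\alpha F$ exists and $\partial_sF$ is jointly continuous. By (3.4),
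$$
\theta\longmapsto e^{\varepsilon^2\theta/2}\,F\big(t+C_1\ell^2\theta,\;\rho+\delta-6\ell^{-d/2}\theta\big)
$$
is nonincreasing on $[0,r]$. Its value at $0$ is at most $\sigma^2$. This gives the claim for $t'=t+C_1r\ell^2$, and (3.2) extends it to larger $t'$.

For the lower deviations, apply the claim to the holes, at density $1-\rho$, with the increasing function $\eta\mapsto-f(1-\eta)$. Adding the two bounds proves the lemma. ∎

**Proof of Theorem 2.1.** We may assume $0<\rho<1$. A cylinder function $f$ is the difference of
$$
f_1=\sum_x\|\nabla_xf\|_\infty\,\eta(x)\qquad\text{and}\qquad f_1-f .
$$
Both are increasing and have norm at most $2|\!|\!|f|\!|\!|$. So we may assume that $f$ is as in Lemma 3.2. Its oscillation is then at most $1$, and $\sigma(0)\le1$.

Take $\varepsilon=2^{-d-1}$ and fix $r_0$ with $\sqrt2\,e^{-\varepsilon^2r_0/4}\le\varepsilon$. Lemma 3.2 and the triangle inequality give, for all $t$ and $\ell$,
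$$
\sigma(t+C_1r_0\ell^2)\le2^{-d}\sigma(t)+6r_0\,\ell^{-d/2}.
$$
Use this successively with $\ell=2,4,8,\dots$. At time $t_j=C_1r_0(4+\dots+4^j)$ we get $\sigma(t_j)\le C2^{-jd/2}$. Since $\sigma$ is nonincreasing,
$$
\sigma(t)\le C(1+t)^{-d/4}. \tag{3.5}
$$

Next we show that, for all $r\ge1$ and $t\ge0$,
$$
\nu_\rho\big\{|u_t-\tilde f(\rho)|>C\,r^{1+d/4}(1+t)^{-d/4}\big\}\le2e^{-r/2}. \tag{3.6}
$$
If $t\le2C_1r$ and $C$ is large, the event is empty. Otherwise apply Lemma 3.2 between the times $t/2$ and $t$, with
$$
\varepsilon=1,\qquad \ell=\big\lfloor(t/2C_1r)^{1/2}\big\rfloor,\qquad \sigma=C(1+t)^{-d/4}.
$$
By Chebyshev's inequality, $|u_t-\tilde f(\rho)|$ exceeds $6r\ell^{-d/2}+2\sigma$ with probability at most $2e^{-r/2}$. This is (3.6).

Integrating (3.6) gives (a). Part (b) follows from (a), applied to $S$ and to $S^*$, because the covariance equals
$$
\big\langle S^*(t/2)f'-\nu_\rho f',\;S(t/2)f-\nu_\rho f\big\rangle .
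$$
For (c), apply (3.6) with $r=2(d+2)\log n$ at the times in $[n,n+1]\cap n^{-d}\mathbb Z$, and use the Borel–Cantelli lemma. Between consecutive such times $u_t$ changes by at most $\|Lf\|_\infty n^{-d}\le2n^{-d}$. ∎

**Proof of Theorem 2.3.** The upper bounds in (a) and (b) are contained in Theorem 2.1.

For the lower bounds, put $a_x=\nu_\rho(\nabla_xS(t)f)$. By (2.1), $\sum_xa_x=\tilde f'(\rho)$, and Bessel's inequality gives $V(t)\ge\chi\sum_xa_x^2$. Suppose that $R\ge1$ satisfies
$$
\mathbb P(|X_t-vt|>R)\le\frac{|\tilde f'(\rho)|}{2\,|\!|\!|f|\!|\!|}.
$$
By (2.2), the sum of $a_x$ over the sites with $|x+vt|\le R+C$ has modulus at least $|\tilde f'(\rho)|/2$. The Schwarz inequality then yields $V(t)\ge cR^{-d}$. By Lemma 3.3 below, we may take $R=C\sqrt t$ in case (a) and $R=C\sqrt t\log t$ in case (b). By (2.3), we may take $R=Ct^{2/3}$ in case (c).

It remains to prove the upper bound in (c). We may assume that $f$ is increasing and $|\!|\!|f|\!|\!|\le1$. The idea is that, at two nearby densities, $u=S(t)f$ depends on disjoint parts of the initial configuration.

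Let $\varepsilon$ be small, $\Delta=t^{-1/3+2\varepsilon}$ and $\rho'=\rho+\Delta$. Use independent uniform variables, one for each site, to construct configurations $\eta\le\eta'$ with laws $\nu_\rho$ and $\nu_{\rho'}$. Let $\Lambda$ be the set of sites closer to $-v(\rho)t$ than to $-v(\rho')t$. These two points are at distance $2|m|t^{2/3+2\varepsilon}$. Define
$$
w=E[u(\eta)\mid\eta_\Lambda],\qquad w'=E[u(\eta')\mid\eta'_{\Lambda^c}].
$$
Lemma 3.1 (b) with $\ell=1$, together with (2.2) and (2.3) at the two densities, gives for large $t$
$$
E|u(\eta)-w|+E|u(\eta')-w'|\le C/t .
$$
Since $u(\eta)\le u(\eta')$, it follows that $E(w-w')_+\le C/t$. The variables $w$ and $w'$ are independent, and $Ew'=\tilde f(\rho')\le\tilde f(\rho)+\Delta$. By Jensen's inequality, $E(w-\tilde f(\rho)-\Delta)_+\le C/t$. Therefore
$$
\nu_\rho\big[(u-\tilde f(\rho)-\Delta)_+\big]\le C/t .
$$
The same argument with $\rho'=\rho-\Delta$ bounds the lower deviations. As $|u-\tilde f(\rho)|\le1$, we conclude that $V(t)\le C\Delta^2+C/t\le Ct^{-2/3+4\varepsilon}$. ∎

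**Proof of Theorem 2.4.** By linearity we may assume that $f$ is increasing. Put
$$
\bar u_t=S(t)f-\nu_\rho f,\qquad Z_t=\tilde f'(\rho)\sum_xg_t(x+vt)(\eta(x)-\rho).
$$
Both $t^{d/4}\bar u_t$ and $t^{d/4}Z_t$ are bounded in every $L^q$, by Theorem 2.1 and Hoeffding's inequality respectively. By interpolation it suffices to prove (a) for $q=2$.

*Step 1: choice of times.* We reduce (a) to sequences of times along which
$$
t^{1+d/2}\,\mathcal E(\bar u_t)\quad\text{is bounded.} \tag{3.7}
$$
Let $0<\varepsilon<1/4$. By (3.3) and Theorem 2.1, there is $s\in[(1-2\varepsilon)t,(1-\varepsilon)t]$ with $\mathcal E(\bar u_s)\le C\varepsilon^{-1}s^{-1-d/2}$. Since $S(t-s)$ is a contraction,
$$
\|\bar u_t-Z_t\|\le\|\bar u_s-Z_s\|+\|S(t-s)Z_s-Z_t\| .
$$
By Jensen's inequality and (2.2), the square of the last term is at most
$$
\mathbb E\big(Z_s(\eta_{t-s})-Z_t(\eta_0)\big)^2=\chi\,\tilde f'(\rho)^2\sum_y\pi_{t-s}(y)\sum_x\big[g_s(x+y+vs)-g_t(x+vt)\big]^2 .
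$$
The inner sum is at most $Ct^{-d/2}\min\{1,\;\varepsilon^2+|y-v(t-s)|^2/t\}$. By Lemma 3.3 with $K=\varepsilon^{-1/4}$, the whole expression is at most $C\varepsilon^{1/4}t^{-d/2}$ for large $t$. As $\varepsilon$ is arbitrary, the reduction follows.

Fix a sequence $t\to\infty$ satisfying (3.7). With $N=\lfloor\sqrt t\rfloor$ and $y=\lfloor vt\rfloor$, put
$$
U=N^{d/2}\,\tau_y\bar u_t,\qquad Z=\tilde f'(\rho)\,Y(g_1).
$$
Since $\|N^{d/2}\tau_yZ_t-Z\|\to0$, it suffices to show that $\|U-Z\|\to0$ along a subsequence.

*Step 2: $U$ is close to a function of finitely many averages.* By a *trigonometric polynomial* we mean a finite sum $\Phi=\sum_jc_je^{iY(G_j)}$, where the $c_j\in\mathbb C$ and the real functions $G_j\in C_c^\infty$ do not depend on $t$. We claim that, along a subsequence,
$$
\text{for every }\varepsilon>0\text{ there is a trigonometric polynomial }\Phi\text{ with }\limsup\|U-\Phi\|\le\varepsilon . \tag{3.8}
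$$
By a diagonal argument it is enough to treat one $\varepsilon$.

Let $\ell=\lfloor\delta N\rfloor$. By (3.7) and Lemma 3.1 (a), $\|U-\Pi_\ell U\|\le C\delta$. Fix $\delta$ so that this is small. Let $\Lambda=[-M\ell,M\ell)^d$ and $U'=\nu_\rho(\Pi_\ell U\mid\eta_\Lambda)$. By Lemma 3.1 (b), (2.2) and Lemma 3.3, for large $t$,
$$
\|\Pi_\ell U-U'\|_1\le C\delta^{-d/2}\,\mathbb P\big(|X_t-vt|\ge M\ell/2\big)\le C\,\delta^{-d/2-1}M^{-1}.
$$
The functions $\Pi_\ell U$ and $U'$ are bounded in $L^4$, uniformly in $\delta$ and $M$. So their difference is also small in $L^2$ when $M$ is large. Fix such an $M$. By the same $L^4$ bound, truncating $U'$ at a large fixed height changes it little in $L^2$.

The truncated function has the form $\psi_t(\xi_t)$. Here $\xi_t$ is the vector of the centered particle numbers of the $(2M)^d$ blocks of $\Lambda$, divided by $\ell^{d/2}$. The functions $\psi_t$ on $\mathbb R^{(2M)^d}$ are uniformly bounded and increasing in each coordinate.

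By Helly's selection principle, a subsequence of $\psi_t$ converges to an increasing function $\psi$ at every continuity point of $\psi$, hence almost everywhere. By monotonicity, $\psi_t(z_t)\to\psi(z)$ whenever $z_t\to z$ and $z$ is such a point. The vector $\xi_t$ converges in law to a nondegenerate Gaussian vector $\xi$. Consequently, for every bounded continuous $T$,
$$
E|\psi_t(\xi_t)-T(\xi_t)|^2\to E|\psi(\xi)-T(\xi)|^2 .
$$
Choose a finite combination $T$ of characters for which the right side is small. Each linear form in $\xi_t$ is asymptotically equal in $L^2$ to $Y(G)$, for a step function $G$. Approximating these step functions in $L^2(\mathbb R^d)$ by smooth ones proves (3.8).

*Step 3: identification of the limit.* We show that, for real $G\in C_c^\infty$,
$$
\nu_\rho\big[(U-Z)\,e^{iY(G)}\big]\to0 . \tag{3.9}
$$
A trigonometric polynomial satisfies $\|\tau_x\Phi-\Phi\|\le C_\Phi|x|/N$. By (3.8),
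$$
\lim_{\kappa\to0}\;\limsup\;\sup_{|x|\le\kappa N}\|\tau_xU-U\|=0 .
$$
Let $H$ be a smooth probability density supported in the ball of radius $\kappa$. Up to an error which vanishes as $t\to\infty$ and then $\kappa\to0$, we may replace $U$ by
$$
N^{-d}\sum_xH(x/N)\,\tau_xU=S(t)\,\tau_yW,\qquad W=N^{-d/2}\sum_xH(x/N)\,\tau_x(f-\nu_\rho f).
$$

Expand $f-\nu_\rho f=\sum_{A\ne\emptyset}c_A\Psi_A$. The coefficients with $|A|=1$ add up to $\tilde f'(\rho)$. Hence $W=\tilde f'(\rho)Y(H)+R+O(1/N)$ in $L^2$, where $R$ collects the terms with $|A|\ge2$. By (F) and the central limit theorem, respectively,
$$
\nu_\rho\big[e^{iY(G)}S(t)\tau_yY(H)\big]\to i\chi\,e^{-\frac\chi2\int G^2}\int G\,(g_1*H),
$$
$$
\nu_\rho\big[e^{iY(G)}Y(g_1)\big]\to i\chi\,e^{-\frac\chi2\int G^2}\int G\,g_1 .
$$
These limits agree as $\kappa\to0$. It remains to prove, for fixed $H$, that
$$
\nu_\rho(h_t\,\tau_yR)\to0,\qquad\text{where } h_s=S^*(s)e^{iY(G)} .
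$$

With $b_{x,z}=N^{-d/2}[G((x+z)/N)-G(x/N)]$, we have
$$
L^*e^{iY(G)}=e^{iY(G)}\sum_{x,z}p(-z)\,\eta(x)(1-\eta(x+z))\,(e^{ib_{x,z}}-1).
$$
For each $z$ in the finite range of the jumps, $\sum_xb_{x,z}=0$ and $\sum_xb_{x,z}^2\le CN^{-2}$. So the part of the sum which is linear in $b$ has mean zero and variance $O(N^{-2})$, and the remainder is $O(N^{-2})$. Hence $\|\partial_sh_s\|\le C/N$ for all $s$.

By (3.3), applied to the real and imaginary parts of $h$, there is $s\in[t,t+\sqrt N]$ at which both have $\mathcal E\le CN^{-1/2}$. For each fixed $\ell$, Lemma 3.1 (a) gives
$$
\|h_t-\Pi_\ell h_t\|\le CN^{-1/2}+C\ell N^{-1/4}.
$$
Now $\|R\|\le C$ and $\|h_t\|\le1$, while $\|\Pi_\ell\tau_yR\|\le C\ell^{-d/2}$ by Lemma 3.1 (c). Therefore $\limsup|\nu_\rho(h_t\,\tau_yR)|\le C\ell^{-d/2}$. Letting $\ell\to\infty$ proves (3.9).

*Step 4: conclusion.* The function $Z$ also has property (3.8). Indeed $Y(g_1)$ is close to $Y(G)$ for some $G\in C_c^\infty$, and $Y(G)$ is close to $\theta^{-1}\sin(\theta Y(G))$ for small $\theta$. So for each $\varepsilon$ there is a trigonometric polynomial $\Phi$ with $\limsup\|U-Z-\Phi\|\le\varepsilon$. By (3.9),
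$$
\limsup\|U-Z\|^2\le\limsup\big|\nu_\rho[(U-Z)\Phi]\big|+C\varepsilon=C\varepsilon .
$$
This proves (a).

Part (b) follows because $\sum_xg_t(x+vt)^2=g_{2t}(0)(1+o(1))$. For (c), write
$$
\chi\,\pi_t(y)=\big\langle S^*(t/2)\Psi_{\{0\}},\;S(t/2)\Psi_{\{y\}}\big\rangle .
$$
The semigroup $S^*$ is the image of $S$ under the reflection $x\mapsto-x$, so (a) applies to both factors. Uniformly in $y$, we get
$$
\pi_t(y)=\sum_xg_{t/2}(x-vt/2)\,g_{t/2}(y-vt/2-x)+o(t^{-d/2})=g_t(y-vt)+o(t^{-d/2}).\qquad\blacksquare
$$

We end with the estimate on the second class particle used above. Bounds of this type are known from resolvent methods. The short proof below uses only Lemma 3.1 and (3.3).

**Lemma 3.3.** *Let $p$ have finite range and let $0<\rho<1$. Put $\beta(t)=1$ if $d\ge3$ or $m=0$, and $\beta(t)=\log t$ if $d=2$ and $m\ne0$. In these cases, for all $t\ge3$ and $K\ge1$,*
$$
\mathbb P\big(|X_t-vt|>K\beta(t)\sqrt t\,\big)\le C/K .
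$$

*Proof.* We may assume that $K$ is large. In this proof, let $N=K\beta(t)\sqrt t/2$. Fix a nonzero smooth function $\phi\ge0$ supported in the unit ball, and put
$$
\phi_s(x)=\phi\Big(\frac{x-vs}N\Big),\qquad A_s=\sum_x\phi_s(x)\,\Psi_{\{x\}},\qquad h_s=S^*(s)A_0 .
$$
Then $\|A_s\|^2=\chi N^d\big(\int\phi^2+O(1/N)\big)$. We have
$$
\eta(x)(1-\eta(x+z))=\chi+(1-\rho)\Psi_{\{x\}}-\rho\,\Psi_{\{x+z\}}-\Psi_{\{x,x+z\}} .
$$
In $(\partial_s+L)A_s$ the constant terms add up to zero. The linear terms cancel to first order, by the choice of $v$. Taylor's formula thus gives, in $L^2$,
$$
(\partial_s+L)A_s=-W_s+O(N^{d/2-2}),\qquad W_s=\sum_{x,z}p(z)\,\big(z\cdot\nabla\phi_s(x)\big)\,\Psi_{\{x,x+z\}} .
$$

We claim that, for $h\in\mathcal C$,
$$
|\langle W_s,h\rangle|\le CN^{d/2-1}\big(\beta(t)\,\mathcal E(h)^{1/2}+t^{-1/2}\|h\|\big). \tag{3.10}
$$
Suppose first that $d\ge2$. Choose $J$ with $2^{J-1}<\sqrt t\le2^J$ and write
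$$
\langle W_s,h\rangle=\sum_{j=0}^{J-1}\big\langle\Pi_{2^j}W_s,\,(\Pi_{2^j}-\Pi_{2^{j+1}})h\big\rangle+\langle\Pi_{2^J}W_s,h\rangle .
$$
By Lemma 3.1 (c), $\|\Pi_{2^j}W_s\|\le CN^{d/2-1}2^{-jd/2}$. By Lemma 3.1 (a), $\|(\Pi_{2^j}-\Pi_{2^{j+1}})h\|\le C2^j\mathcal E(h)^{1/2}$. Summing over $j$ gives (3.10) when $d\ge3$, and when $d=2$ with $\beta(t)=\log t$.

Suppose now that $m=0$, in any dimension, and let $e$ be a unit lattice vector. Since $\sum_zzp(z)=0$, we may replace $\Psi_{\{x,x+z\}}$ by $\Psi_{\{x,x+z\}}-\Psi_{\{x,x+e\}}$ in $W_s$. This difference changes sign when the sites $x+z$ and $x+e$ are exchanged. Its inner product with $h$ is therefore at most $\|h(\eta^{x+z,x+e})-h(\eta)\|$ in modulus. Each such exchange is a product of a bounded number of nearest-neighbor exchanges. The Schwarz inequality in $x$ gives (3.10) with $\beta=1$.

We have $\frac{d}{ds}\langle A_s,h_s\rangle=\langle(\partial_s+L)A_s,h_s\rangle$. Also $\|h_s\|\le\|A_0\|$, and $\int_0^t\mathcal E(h_s)\,ds\le C\|A_0\|^2$ by (3.3). Hence (3.10) yields
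$$
\langle A_t,h_t\rangle\ge\|A_0\|^2-CN^d\Big(\frac t{N^2}+\frac{\beta(t)\sqrt t}N\Big)\ge\|A_0\|^2\,(1-C/K).
$$
On the other hand, by (2.2),
$$
\langle A_t,h_t\rangle=\chi\sum_y\pi_t(y)\sum_x\phi_0(x)\phi_t(x+y)\le\|A_0\|\,\|A_t\|\;\mathbb P(|X_t-vt|\le2N),
$$
because the inner sum vanishes when $|y-vt|>2N$. Comparing the two bounds proves the lemma. ∎
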